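\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{rema}{Remark}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\G}{\mathcal G}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}

\title{Torsion classes which are never algebraic, and torsion cycles in all levels of the Saito filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a smooth complex projective variety of dimension $d$. Soul\'e and Voisin \cite{SV} showed that, with $d$ fixed, the cycle class map $\CH^c(X)\to H^{2c}(X,\Z)$ can miss torsion classes, and kill torsion cycles, of arbitrarily large prime order. Can such a class stay non-algebraic however the complex structure is changed? And how deep in the Chow group can such a cycle lie?

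The classes of Atiyah and Hirzebruch \cite{AH}, \cite{T1} are non-algebraic for a topological reason, hence for every projective structure. But this obstruction only sees primes $p\leq d$ (\cite{SV}, Th.~1), and it never applies to classes of curves. For each prime $p\geq5$, Theorem~3 of \cite{SV} gives a non-algebraic class of order $p$ with $(c,d)=(3,5)$. Benoist and Ottem \cite{BO} reached the smallest case, $(c,d)=(2,3)$, with a class of order $2$; see also \cite{CT}. In these examples the variety is taken very general, and the classes of \cite{SV} do become algebraic for a dense set of parameters.

We remove the genericity assumption entirely. Whenever $2\leq c\leq d-1$, we realize any finite abelian group as a subgroup of $H^{2c}(X,\Z)$ whose non-zero elements are non-algebraic on \emph{every} smooth projective variety homotopy equivalent to $X$ (Theorem \ref{classes}). Thus the homotopy type of a threefold can obstruct the algebraicity of torsion classes of any order. Outside this range of $(c,d)$ all torsion classes are algebraic.

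The depth of a cycle is measured by the filtration of Hiroshi Saito \cite{Sa}: the group $F^k\CH^c(X)$ is generated by the images, under correspondences, of products of $k$ cycles whose integral cohomology classes are zero. Put $F^\infty=\bigcap_kF^k$. Theorems 4 and 5 of \cite{SV} give, for $p\geq5$, a non-divisible $p$-torsion cycle in $F^k\CH^{3k}$ of a variety of dimension $5k$, and the authors ask whether $F^{c+1}\CH^c$ can contain non-zero torsion. Schreieder \cite{Sr} and Alexandrou \cite{Al} later found infinitely many non-divisible torsion cycles of any given order on fivefolds. Recently Ottem gave a threefold $X$ with a non-zero homologically trivial idempotent correspondence (\cite{O}, Prop.~3.1, an observation which he credits to Voisin). This correspondence is an element of $F^\infty\CH^3(X\times X)$, so the filtration is already known not to be separated in dimension six.

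We construct, for every $n\geq2$, a \emph{fourfold} with a cycle of order $n$ in $F^\infty\CH^3$ which still has order $n$ in $\CH^3/n$, hence in the Griffiths group. The same then holds whenever $3\leq c\leq d-1$ (Theorem \ref{cycles}). For all other $(c,d)$ the group $F^2\CH^c$ is already torsion free, so this settles the question of \cite{SV} for every order, codimension and dimension. We also find a single abelian fourfold for which $F^\infty\CH^3$ contains infinitely many independent copies of $\Q/\Z$ (Theorem \ref{abelian}).

Section 1 contains the vanishing lemma behind Theorems \ref{classes} and \ref{cycles}. Section 3, which produces cycles in $F^\infty$ from complete families of curves, is independent of the first two sections.

\section{A specialization argument}

Let $X$ be a proper scheme over an algebraically closed field. We call a class $u\in H^i_{\text{\'et}}(X,\Z/n)$ \emph{thin} if its restriction to every closed subscheme of dimension $<i$ is zero. Thin classes form a subgroup. We call a class of degree one \emph{split} if the corresponding torsor is trivial over the residue field of each point of the scheme $X$. Pull-backs of split classes are split.

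\begin{lemm}\label{thin}
Let $\mathcal X$ be a proper scheme over a valuation ring with algebraically closed fraction field, and let $u\in H^i_{\text{\rm\'et}}(\mathcal X,\Z/n)$. The restriction of $u$ to the generic fibre is thin in each of the following cases:

{\rm a)} the residue characteristic is $p>0$ and $n$ is a power of $p$;

{\rm b)} on the closed fibre, $u$ is a cup product of $i$ split classes.
\end{lemm}

\pf Let $W$ be a closed subscheme of dimension $<i$ of the generic fibre. Its closure $\mathcal W$ is flat and proper, so the closed fibre $W_0$ has dimension $<i$. The ring is strictly henselian, hence $H^i(\mathcal W,\Z/n)=H^i(W_0,\Z/n)$ by proper base change. In case a) this group is zero by Artin--Schreier theory (\cite{SGA}, X, 5.2). In case b), a split torsor is a Nisnevich covering of its base, so its class comes from Nisnevich cohomology. Thus $u|_{W_0}$ comes from $H^i_{\rm Nis}(W_0,\Z/n)$, which vanishes because $i>\dim W_0$ (\cite{MV}, \S3, Prop.~1.8).
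\cqfd

Case b) is a form of the degeneration arguments of Gabber and of Benoist and Ottem (see \cite{BO}, \cite{CT}). We shall apply case a) at a prime of ordinary reduction. The use of such primes goes back to Bloch and Esnault \cite{BE}, and Diaz \cite{D} applied their method to the integral Hodge conjecture for quotient varieties.

\section{Application to non-algebraic classes}

\begin{theo}\label{classes}
Let $M$ be a finite abelian group and let $2\leq c\leq d-1$. There exist a smooth complex projective variety $X$ of dimension $d$ and an embedding $M\subset H^{2c}(X,\Z)$ with the following property. For every smooth complex projective variety $X'$ and every homotopy equivalence $f:X'\to X$, no non-zero element of $f^*M$ is algebraic.
\end{theo}

In particular these classes are non-algebraic on every smooth projective deformation of $X$. The variety $X$ will have a finite cover which maps to an abelian variety with complex multiplication, and we shall see that the homotopy type determines this abelian variety. The idea of forcing a Hodge structure by topological data is due to Voisin \cite{V}.

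We start with the construction. Choose $n\geq2$ and $r\geq1$ with $M\subset(\Z/n)^r$, and a prime $q\equiv-1\pmod{8n}$. The field $K=\Q(\sqrt{-q})$ lies in $\Q(\mu_q)$, and every prime $p\mid n$ splits in $K$. Put $L=\Z[\mu_q]$ and $B=L_\R/L$, with the complex structure given by $K\otimes\R=\C$. This abelian variety has an action of $L$, and is isogenous to a power of an elliptic curve with complex multiplication by $K$. If $V$ is its tangent space, $V\oplus\overline V=L_\C$ is the sum of the non-trivial characters of $\mu_q$, each taken once.

For each $p\mid n$, fix an isomorphism $\C\simeq\overline\Q_p$. As $p$ splits in $K$, the variety $B$ extends to an abelian scheme over $\overline\Z_p$ with ordinary closed fibre $B_0$. Reduction gives an $L$-linear surjection from $T_pB=L\otimes\Z_p$ onto the non-zero torsion free module $T_pB_0$. Since $L\otimes\Z_p$ is \'etale over $\Z_p$, this is the projection onto a direct factor $R_p$ of that ring. Put
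$$G=\bigoplus_{p\mid n}R_p/n\ \subset\ L/n=B[n],\qquad N=|G|.$$
The group $G$ is stable under $\mu_q$, and reduction at each $p\mid n$ is injective on it. The integer $N$ is a multiple of $n$ with the same prime factors.

Let $\Lambda$ be the quotient of the group ring $\Z[G]$ by the sum of the elements of $G$. It is a lattice with an action of $G\rtimes\mu_q$, it has no non-zero $G$-invariant, and it carries the augmentation $\epsilon:\Lambda\to\Z/N$. The group $\G=(G\rtimes\mu_q)\times\mu_q$ acts on
$$A=B\times(B\otimes\Lambda)\times B^r$$
as follows, for $g\in G$, $\xi$ in the first copy of $\mu_q$ and $\xi'$ in the second:
\begin{align*}
g(x,y,z)&=(x+g,\ (1\otimes g)y,\ z),\\
\xi(x,y,z)&=(\xi x,\ (1\otimes\xi)y,\ z),\\
\xi'(x,y,z)&=(x,\ (\xi'\otimes1)y,\ \xi'^{-1}z).
\end{align*}
The induced representation on $W={\rm Lie}\,A=W_1\oplus W_2\oplus W_3$ satisfies
\begin{equation}\label{rigid}
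{\rm Hom}_\G(W,\overline W)=0.
\end{equation}
Indeed, the second copy of $\mu_q$ only allows maps $W_1\to\overline W_1$, $W_2\to\overline W_3$ and $W_3\to\overline W_2$. The first copy of $\mu_q$ excludes the first kind. The group $G$ excludes the other two, as it acts trivially on $W_3$ and without invariants on $W_2$.

Let $\phi:L\to\Z/N$ be the homomorphism whose $p$-part is induced by $L\to R_p$ followed by the trace $R_p\to\Z_p$. It is surjective; fix $x_0$ with $\phi(x_0)=1$. Writing the trace as a sum of distinct embeddings of $L$ and using the orthogonality of characters, we get
\begin{equation}\label{orth}
\sum_{\xi\in\mu_q}\phi(\xi x_0)\,\phi(\xi^{-1})=q\,\phi(x_0)=q.
\end{equation}
The $G$-invariant character $\phi\otimes\epsilon$ of $L\otimes\Lambda$ defines a pointed $\Z/N$-torsor over $B\otimes\Lambda$. The action of $G$ lifts to this torsor, because $G$ fixes the origin. Its pull-back to $A$ therefore descends to a class $a\in H^1(A/G,\Z/N)$. In the same way $\phi$, on the $j$-th factor of $B^r$, gives $b_j\in H^1(A/G,\Z/N)$.

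Let $\mathcal A$ be the abelian scheme over $\overline\Z_p$ extending $A$. The group $G$ acts freely on $\mathcal A$. The $p$-parts of our characters factor through the Tate modules of the closed fibres, so the construction just made extends the $p$-parts of $a$ and $b_j$ to $\mathcal A/G$. By Lemma \ref{thin} a),
\begin{equation}\label{curves}
a\cup b_j\ \hbox{vanishes on every curve in}\ A/G.
\end{equation}

By Serre's construction \cite{Se}, $\G$ acts freely on some simply connected smooth projective variety $Y$. Let $X_3$ be a smooth three-dimensional linear section of $P=(A\times Y)/\G$ in a projective embedding, and put
$$X=X_3\times\PP^e,\qquad e=d-3.$$
By the Lefschetz theorem, $X_3\to P$ is an isomorphism on $\pi_1$ and on $H_2$. Define $\lambda_j:H_2(X_3,\Z)\to\Z/N$ as the composite
$$H_2(P,\Z)\to H_2((A\times Y)/G,\Z)\to H_2(A/G,\Z)\xrightarrow{\,a\cup b_j\,}\Z/N,$$
where the first map is the transfer. Let $t_i\in H_2(P,\Z)$ be the image of $(x_0\otimes1)\wedge1_i\in H_2(A,\Z)$, where $1_i$ is the element $1$ of the $i$-th summand of $L^r$. The $G$-translates of this class have sum zero, so $Nt_i=0$. Summing its translates under $\G/G=\mu_q^2$ and using (\ref{orth}), we find $\lambda_j(t_i)=\pm q^2\delta_{ij}$. So the $t_i$ generate a subgroup $(\Z/N)^r$ of $H_2(X_3,\Z)=H^4(X_3,\Z)$ on which $(\lambda_1,\dots,\lambda_r)$ is injective. We embed $M$ in this subgroup, and then in $H^{2c}(X,\Z)$ by $\alpha\mapsto\alpha\times h^{c-2}$, where $h$ is the hyperplane class of $\PP^e$.

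Now let $f:X'\to X$ be as in the theorem. The $\G$-covering $A\times Y\to P$ induces coverings $\widetilde X_3\to X_3$ and $\widetilde X'\to X'$. We obtain a continuous $\G$-equivariant map $\psi:\widetilde X'\to A$, which is an isomorphism on $\pi_1$.

\begin{lemm}\label{hol}
The map $\psi$ is equivariantly homotopic to a holomorphic or antiholomorphic map.
\end{lemm}

\pf We use $\psi_*$ to identify ${\rm Alb}(\widetilde X')$ with $A$ as a real torus. Then $\psi$ is homotopic to the Albanese map, and $H=H_1(A,\R)$ has two $\G$-invariant complex structures: the given one $J$, and the structure $J'$ of the Albanese variety. We first show that $J'=\pm J$.

Let $\kappa$ be a K\"ahler class on $X'$ and put $\Omega=\psi_*(\kappa^e\cap[\widetilde X'])\in\bigwedge^6H$. For $J'$, this class has type $(3,3)$ and is non-negative on products of three semipositive $(1,1)$-forms. If $e>0$, the coefficient of $f^*h$ in $\kappa$ is non-zero, since $\kappa^d\neq0$. So in all cases $\Omega$ is a non-zero multiple of the image of $[\widetilde X_3]$ in $H_6(A,\R)$. The hyperplane class of $P$ pulls back to a sum $\theta+\theta_Y$ of ample classes on $A$ and $Y$. Hence that image is Poincar\'e dual to a positive multiple of $\theta^{\dim A-3}$. Therefore $\Omega$ is a non-zero multiple of $\omega^3$, where $\omega\in\bigwedge^2H$ is dual to the symplectic form $\theta$.

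Let $\partial$ be the derivation of $\bigwedge H$ extending $J'$. We have $0=\partial(\omega^3)=3\omega^2\wedge\partial\omega$. As $\dim A\geq4$, multiplication by $\omega^2$ is injective on $\bigwedge^2H$, so $\omega$ has type $(1,1)$ for $J'$. In a suitable complex basis, $\omega=\sum\varepsilon_i\,v_i\wedge J'v_i$ with $\varepsilon_i=\pm1$. By the positivity of $\Omega$, all products of three $\varepsilon_i$ with distinct indices are equal. As $\dim A\geq4$, the $\varepsilon_i$ are equal to one sign $\varepsilon$. Thus $\theta$ is a K\"ahler form for $\varepsilon J'$ as well as for $J$.

Write $H_\C=W\oplus\overline W$ and let $W'$ be the $(1,0)$-part for $\varepsilon J'$. The Hermitian form attached to $\theta$ is positive on $W'$ and negative on $\overline W$. So $W'$ is the graph of a $\G$-linear map $W\to\overline W$, and (\ref{rigid}) gives $\varepsilon J'=J$.

The Albanese map is therefore a holomorphic or antiholomorphic map to $A$. It can be written $\psi+\delta$, with $\delta:\widetilde X'\to H$ continuous. For $\gamma\in\G$, the function $\delta(\gamma x)-\gamma\delta(x)$ is constant, by the functoriality of the Albanese map. Translate that map so that $\delta$ has mean zero for a $\G$-invariant volume form. Then these constants vanish, and $\psi+s\delta$, $0\leq s\leq1$, is an equivariant homotopy.
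\cqfd

\noindent{\bf Proof of Theorem \ref{classes}.} Let $Z$ be a curve in $X'$. By Lemma \ref{hol}, the class of its inverse image in $\widetilde X'/G$ is sent by $\psi$ to a class of $A/G$ supported on an algebraic curve. By (\ref{curves}), each $\lambda_j$ vanishes on the image of $[Z]$ in $H_2(X_3,\Z)$. This proves the theorem when $c=d-1$.

If $c<d-1$, then $e>0$, and we claim that $f^*h$ is a divisor class. The argument is Deligne's (see \cite{V}). The cone $\{x^{e+1}=0\}$ in $H^2(X',\C)$ is the union of the line $\C f^*h$ and of a subset of the hyperplane $f^*H^2(X_3,\C)$. This line is thus an irreducible component of the cone. It is therefore preserved by the circle action defining the Hodge structure and, being real, it has type $(1,1)$. This proves the claim. Multiplication by $f^*h^{d-1-c}$ now reduces us to the case $c=d-1$.
\cqfd

\section{On the Hiroshi Saito filtration}

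Correspondences preserve each $F^k$. A composite of $k$ homologically trivial correspondences maps the Chow group into $F^k$: to see this, pull all of them back to the product of the varieties involved. We shall produce such correspondences in pairs.

\begin{lemm}\label{ghost}
If two composable correspondences between smooth projective varieties both act as zero on integral cohomology, the integral class of their composite is zero.
\end{lemm}

\pf By the K\"unneth formula and Poincar\'e duality, the class of a correspondence from $U$ to $U'$ is the same thing as the induced morphism from $R\Gamma(U,\Z)$ to a shift of $R\Gamma(U',\Z)$ in the derived category of abelian groups. These complexes are the sums of their shifted cohomology groups. A morphism which is zero on cohomology has only components in ${\rm Ext}^1$, and ${\rm Ext}^2$ vanishes over $\Z$.
\cqfd

Let $W$ be a smooth projective variety. We call $w\in\CH^*(W)$ \emph{admissible} if $w$ is torsion and is fixed by a self-correspondence $\rho$ of degree zero whose cohomology class is torsion. The primary components of an admissible cycle are admissible.

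Let $\ell$ be a prime. Let $Y\to B$ be a smooth projective family over a smooth connected projective curve, whose fibres have torsion free cohomology, and let $b\in B$. Let $\pi$ be a relative self-correspondence of degree zero with $\pi\circ\pi=\mu\pi$, where $\mu$ is an integer prime to $\ell$. Assume that $\pi$ kills $H^j(Y_b,\Z)$ for $j\neq3$, and put $V=\pi H^3(Y_b,\Z_{(\ell)})$.

\begin{prop}\label{tower}
Assume that $\nu V\subset(\gamma-1)V$ for some $\gamma\in\pi_1(B,b)$ and some integer $\nu\neq0$. Let $z\in\CH^*(Y)$ satisfy $\pi z=\mu z$. Then, for every admissible $\ell$-primary cycle $w\in\CH^*(W)$ and every $k$,
$$\nu^{2k}\,w\times z_b\in F^k\CH^*(W\times Y_b).$$
\end{prop}

\pf Choose an integer $\mu'$ prime to $\ell$ such that the class of $\rho'=\mu'\rho$ is killed by some power $\ell^r$. For $j\leq r$, the idempotent $\pi/\mu$ acts on the Leray spectral sequence of $Y\to B$ with coefficients $\Z/\ell^j$, and cuts out a single row. So
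$$\pi H^*(Y,\Z/\ell^j)=H^{*-3}(B,V/\ell^j),$$
compatibly with \'etale base change. The groups $H^0$ and $H^2$ on the right are the invariants and coinvariants of $\pi_1(B,b)$. They are killed by $\nu$, since $\nu(\gamma-1)^{-1}$ is an endomorphism of $V$.

Let $x\in H^1(B,V/\ell^j)$. After subtracting a coboundary, we can represent $\nu x$ by a cocycle on $\pi_1(B,b)$ which vanishes at $\gamma$. The zero set of this cocycle is a subgroup of finite index containing $\gamma$, on which $\nu x$ dies. Intersecting these subgroups over the finitely many $j$ and $x$, we get a pointed connected finite \'etale cover $B_1\to B$ to which the loop $\gamma$ lifts. Let $g:Y_1\to Y$ be the induced cover. Then the correspondence $\Gamma_0=\nu\,g^*\circ\pi$ acts as zero on cohomology with coefficients $\Z/\ell^j$, for all $j\leq r$.

The hypothesis still holds over $B_1$, so we can repeat the construction. We obtain a tower of smooth projective families $Y_i\to B_i$, all with the fibre $Y_b$, and correspondences $\Gamma_i$ from $Y_i$ to $Y_{i+1}$ with the same vanishing property.

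Being killed by $\ell^r$, the endomorphism $\rho'$ of $R\Gamma(W,\Z)$ factors through $R\Gamma(W,\Z/\ell^r)$. As a complex of abelian groups, the latter is a sum of shifts of groups $\Z/\ell^j$ with $j\leq r$. Hence $\rho'\times\Gamma_i$ acts as zero on integral cohomology. By Lemma \ref{ghost}, the composite of the first $2k$ of these correspondences sends $w\times z$ into $F^k$. The restriction of the resulting cycle to $W\times Y_b$ is $(\mu\mu'\nu)^{2k}\,w\times z_b$. As $w$ is $\ell$-primary, the factor $\mu\mu'$ can be removed.
\cqfd

The families that we need come from the following standard fact.

\begin{lemm}\label{complete}
Let $m\geq3$. A pointed smooth projective curve $(D,o)$ of genus $g\geq3$ is a fibre of a smooth family of pointed curves, over a smooth connected projective curve, whose monodromy group consists of all the mapping classes of $(D,o)$ acting trivially on $H_1(D,\Z/m)$.
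\end{lemm}

\pf Let $\mathcal M$ be the smooth connected moduli space of curves of genus $g$ with symplectic level $m$ structure. By normalizing the Satake compactification of $M_g$, we get a projective compactification of $\mathcal M$ with boundary of codimension at least $2$ (\cite{HM}, Ch.~2). A general complete intersection curve of large degree through a point $[D]$ is smooth and misses the boundary. Its fundamental group surjects onto $\pi_1(\mathcal M)$, by the Lefschetz theorem for $\mathcal M\setminus[D]$ (\cite{GM}, II, 5.1). The universal curve over this complete curve is a smooth projective surface. We take as base a smooth ample curve through $o$ on that surface; its fundamental group surjects onto that of the surface.
\cqfd

For a pointed curve $(D,o)$, let $\pi_o=\Delta_D-D\times o-o\times D$ be the usual projector onto $H^1$. It is defined in families as well.

\begin{prop}\label{diag}
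{\rm 1)} Let $(D_0,o)$ be a pointed curve of genus $g\geq3$, and let $D\to D_0$, $x\mapsto\bar x$, be a connected cyclic \'etale cover of odd prime degree $m$, with group generated by $\tau$. In $D_0\times D\times D$ consider the curves $\Delta=\{(\bar x,x,x)\}$ and $\Delta'=\{(\bar x,x,\tau x)\}$, and put
$$z=(\pi_o\times1\times1)(\Delta-\Delta').$$
Then $w\times z\in F^\infty$ for every admissible $w$ of order prime to $m$.

{\rm 2)} Let $(D,o)$ be a pointed curve of genus at least $3$, and let $z$ be the image of the small diagonal of $D^3$ under $\pi_o\times\pi_o\times\pi_o$. There is an integer $\nu\neq0$ such that $\nu^{2k}w\times z\in F^k$ for every admissible $w$ and every $k$.
\end{prop}

\pf We may assume that $w$ is $\ell$-primary.

1) Apply Lemma \ref{complete} to $(D_0,o)$. Thanks to the section and the level structure, the cover $D\to D_0$ extends to a cover of the family which is trivial along the section. So $z$ extends too. Put $e=m-\sum_i\tau^i$ and $\pi=\pi_o\times e\times e$. Then $\pi\circ\pi=m^2\pi$. The operator $\sum_i\tau^i$, applied to either of the last two factors, kills $\Delta-\Delta'$, so $\pi z=m^2z$. With coefficients $\Z_{(\ell)}$, the image of $\pi$ in the cohomology of the fibre is
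$$V=H^1(D_0)\otimes eH^1(D)\otimes eH^1(D).$$

Let $\delta$ be a simple closed curve in $D_0\setminus o$ whose inverse image $\tilde\delta$ in $D$ is connected. The $m$-th power of the Dehn twist along $\delta$ belongs to the monodromy group, and it acts on $D$ by the Dehn twist along $\tilde\delta$. Since $\tilde\delta$ is $\tau$-invariant, the action on $eH^1(D)$ is trivial. Since $\ell\neq m$, the action on $H^1(D_0,\F_\ell)$ generates the group of transvections along $\delta$. By the Chinese remainder theorem, every non-zero class modulo $\ell$ is represented by such a $\delta$. So the group generated by these elements maps onto ${\rm Sp}_{2g}(\F_\ell)$. Choose $\gamma$ in this group without the eigenvalue $1$ on $H^1(D_0,\F_\ell)$: for instance, let it act as $-1$ if $\ell$ is odd, and with order three on each handle if $\ell=2$. Then $\gamma-1$ is invertible on $V$, and Proposition \ref{tower} applies with $\nu=1$.

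2) Apply Lemma \ref{complete} with $m=3$, and take $\pi=\pi_o\times\pi_o\times\pi_o$. Choose $\gamma$ acting on the homology of each handle by the same hyperbolic matrix of ${\rm SL}_2(\Z)$, congruent to $1$ modulo $3$. Its eigenvalues on $H^1(D,\Z)^{\otimes3}$ are odd powers of a real number of absolute value $>1$. We take for $\nu$ the determinant of $\gamma-1$ on this lattice.
\cqfd

\section{Application to one-cycles on fourfolds}

\begin{theo}\label{cycles}
Let $n\geq2$ and $3\leq c\leq d-1$. There exist a smooth complex projective variety $X$ of dimension $d$ and a cycle $\zeta\in F^\infty\CH^c(X)$ of order $n$ whose image in $\CH^c(X)/n$ has order $n$. In particular, $\zeta$ has order $n$ modulo algebraic equivalence.
\end{theo}

\begin{rema}{\rm
The range cannot be enlarged. A product of two homologically trivial cycles has trivial Deligne class, so $F^2$ lies in the kernel of the Abel--Jacobi map. This kernel is zero for $c\leq1$, and it is torsion free for $c=2$ (\cite{MS}, \cite{CSS}) and for $c=d$ \cite{R}.}
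\end{rema}

The last assertion of the theorem holds because algebraically trivial cycles form a divisible group. It is enough to treat $(c,d)=(3,4)$: by the projective bundle formula, the cycle $\zeta\times h^{c-3}$ on $X\times\PP^{d-4}$ then gives the general case. Our fourfold will be a product $S\times D\times D$, where $S$ is a surface and $D$ is a curve.

We first construct $S$. Identify $\mu_n$ with $\Z/n$. For $s\neq1$, let $\widetilde C\subset\PP^1\times\PP^1$ be the curve
$$(u^n-1)(v^n-1)=s.$$
It is smooth and connected for $s\neq0$, and it is a union of $2n$ lines for $s=0$. The group $H=\mu_n$, acting diagonally on $(u,v)$, acts freely on it. Put $C=\widetilde C/H$. A second copy $G$ of $\mu_n$ acts on $\widetilde C$ and on $C$ by multiplying $u$. The image $o\in C$ of $(\infty,1)$ is a smooth point fixed by $G$. For $s\neq0$, the curve $C$ has genus $n-1$, and $C/G=\PP^1$.

Assume $s\neq0$, and let $G$ act freely by translations on an elliptic curve $E$. Put
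$$S=(C\times E)/G,$$
and let $a\in H^1(S,\Z/n)$ be the class of the $H$-torsor $(\widetilde C\times E)/G\to S$. The map $S\to E/G$ is a smooth fibration with fibre $C$, and $o$ gives a section. Let $\rho$ be the corresponding relative projector $\pi_o$, viewed as a self-correspondence of $S$. For $y\in E$, let $j_y:C\to S$ be the map $x\mapsto(x,y)$. Put $j=j_0$ and $J=j_*\circ\pi_o$.

\begin{lemm}\label{surface}
The cohomology class of $\rho$ is torsion, $\rho\circ J=J$, and $nJ=0$.
\end{lemm}

\pf The image of $\rho$ in $H^*(S,\Q)$ is $H^1(C,\Q)^G\otimes H^*(E,\Q)=0$. As $j$ is the inclusion of a fibre, $\rho\circ j_*=j_*\circ\pi_o$, whence $\rho\circ J=J$. Finally, choose $y\in E$ whose $G$-orbit is linearly equivalent to $n[0]$. Since $j_y\circ g=j_{g^{-1}y}$, we get
$$n\,j_*=j_{y*}\circ\sum_{g\in G}g_*=j_{y*}\circ\psi^*\circ\psi_*,$$
where $\psi:C\to\PP^1$ is the quotient map. The graph of $\psi$ is linearly equivalent to $C\times\psi(o)+n\,(o\times\PP^1)$, which means that $\psi_*\circ\pi_o=0$.
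\cqfd

Fix an odd prime $m$ not dividing $n$. Let $\varphi_0:D_0\to C$ be a double cover branched at eight distinct points $x_1,\dots,x_8$; the curve $D_0$ has genus $2n+1$. Let $C'\to C$ be a connected cyclic \'etale cover of degree $m$, with group generated by $\tau$. Put $D=D_0\times_CC'$, with its map $\varphi:D\to C$. On $X=S\times D\times D$, with the notation of Proposition \ref{diag}, we define
$$\zeta=(w\times1\times1)(\Delta-\Delta'),\qquad w=J\circ\varphi_{0*}\in\CH^2(D_0\times S).$$
Explicitly, with $\tau$ acting on the last factor,
\begin{equation}\label{explicit}
\zeta=(1-\tau)(Z_1-Z_2-Z_3),
\end{equation}
where $Z_1=\{(j\varphi(x),x,x)\}$, $Z_2=\{(j(o),x,x)\}$, and $Z_3$ is the sum of the curves $j(C)\times(x,x)$ over the points $x$ of the divisor $\varphi^*o$.

By Lemma \ref{surface}, $w$ is killed by $n$, and it is fixed by $1\times\rho$, so it is admissible. Choose a base point $o_0\in D_0$ over $o$. As $J$ kills $[o]$ and $[C]$, we have $w\circ\pi_{o_0}=w$. Thus $\zeta=(w\times1\times1)z$, where $z$ is the cycle of Proposition \ref{diag}, 1). This is the image of the exterior product $w\times z$ under a correspondence. Hence
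$$n\zeta=0\quad\hbox{and}\quad\zeta\in F^\infty\CH^3(X).$$
It remains to prove that $\zeta$ has order $n$ in $\CH^3(X)/n$ when the parameters are very general.

We need a parameter space which includes some degenerate fibres. Let $(E_y)$ be a projective family, over a smooth connected curve, of elliptic curves on which $G$ acts by translations, with one singular fibre $E_0$. We require $E_0$ to be a polygon whose components and nodes are permuted freely by $G$. The universal generalized elliptic curve of level $3n$, near a cusp, provides such a family \cite{DR}. Consider the following data:
\begin{itemize}
\item parameters $s\neq1$ and $y$, and smooth points $x_1,\dots,x_8$ of $C$, lying on the same component as $o$;
\item line bundles $\mathcal P$ and $\mathcal N$ in $\Pic^0(C)$, rigidified at $o$, with $\mathcal P$ of order $m$ and $\mathcal N^{\otimes2}\simeq\mathcal O(\sum x_i-8o)$;
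\item a section of $\mathcal N(4o)^{\otimes2}$ with divisor $\sum x_i$.
\end{itemize}
The relative $\Pic^0$ is a semi-abelian scheme. So the second choice is \'etale over the first, and the third is a $\mathbb G_m$-torsor over the second. The bundle $\mathcal P$ defines $C'$, and the section defines $D_0$.

Let $t_*$ be a point with $s=y=0$, all $x_i$ equal to $o$, and $\mathcal N$ trivial. Let $\overline T$ be the connected component of $t_*$ in the space of these data. It is a smooth variety, and the construction gives a projective family $\mathcal X\to\overline T$. This family is smooth over the open set $T$ where $s\neq0$, $y\neq0$ and the $x_i$ are distinct. Let $\bar\eta$ be the geometric generic point of $T$. The thin classes in $H^3(X_{\bar\eta},\Z/n)$ form a Galois stable subgroup. They therefore define a local subsystem $U_t\subset H^3(X_t,\Z/n)$ on $T$.

Take $t\in T$ in a small polydisc around $t_*$. The $x_i$ then vary freely in a small disc $\DD\subset C$ around $o$. The double cover is trivial over $C\setminus\DD$, because this is so at $t_*$. The inverse image of $\DD$ in $D$ consists of $m$ copies of the double cover of $\DD$ branched at the $x_i$, permuted by $\tau$. Fix one of them, $\Sigma$. An arc in $\DD$ which joins two branch points and avoids the others lifts to a circle in $\Sigma$. By the \emph{class of the arc} we mean the Poincar\'e dual of this circle in $H^1(D,\Z/n)$; it is defined up to sign. Choose a simple path through $x_1,\dots,x_8$, in this order. Let $\delta_1,\dots,\delta_7$ be the classes of its successive arcs, with the circles oriented so that $\delta_i\cdot\delta_{i+1}=1$.

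\begin{lemm}\label{inU}
The class $\beta=a\times(\delta_1\times\delta_2-\delta_5\times\delta_6)$ belongs to $U_t$.
\end{lemm}

\pf We first show that $a\times\delta\times\delta'\in U_t$ whenever $\delta$ and $\delta'$ are the classes of two arcs which are equal or disjoint. Move $t$, inside the polydisc, towards a point $t'$ where $s=y=0$ and where each of the two arcs has been shrunk to a point. The two circles are vanishing cycles of nodes of $D_{t'}$. So $\delta$ and $\delta'$ come from the cohomology of the dual graph of $D_{t'}$. Such classes are trivial on the normalization, hence split.

The class $a$ is split on $S_{t'}$. Indeed, $G$ acts freely on the set of scheme points of $E_0$, and for $s=0$ the group $H$ acts freely on the set of scheme points of $\widetilde C$. So each fibre of the torsor $a$ has $n$ points.

The product of our three split classes on $X_{t'}$ extends over the strict henselization of $\overline T$ at $t'$. Apply Lemma \ref{thin} b) to a valuation ring of $\overline{\C(T)}$ dominating this local ring. It shows that the corresponding class on $X_{\bar\eta}$ is thin, as claimed.

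Now let $2\leq i\leq5$. A half twist along the $i$-th arc lifts to a Dehn twist of $\Sigma$. For one of its two directions, it takes the two adjacent arcs to disjoint arcs with classes $\delta_{i-1}+\delta_i$ and $\delta_{i+1}-\delta_i$. So $U_t$ contains the products of $a$ with each of
$$(\delta_{i-1}+\delta_i)\times(\delta_{i+1}-\delta_i),\qquad\delta_{i-1}\times\delta_{i+1},\qquad\delta_i\times\delta_i.$$
It therefore contains $a\times(\delta_{i-1}\times\delta_i-\delta_i\times\delta_{i+1})$. The sum of these four classes is $\beta$.
\cqfd

For a loop $\gamma$ in $T$, let $X_\gamma\to S^1$ be the induced bundle. The cycles (\ref{explicit}) sweep out a class $\zeta_\gamma\in H_3(X_\gamma,\Z/n)$. The next lemma is a topological variant of the non-divisibility argument of Bloch and Esnault \cite{BE}.

\begin{lemm}\label{wang}
Let $\tilde\beta\in H^3(X_\gamma,\Z/n)$ be a class whose restriction to a fibre $X_t$ lies in $U_t$. If $k\zeta_{\bar\eta}\in n\CH^3(X_{\bar\eta})$, then $k\langle\tilde\beta,\zeta_\gamma\rangle=0$.
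\end{lemm}

\pf There is a closed subset $W\subset X_{\bar\eta}$ of dimension at most two, containing the curves in (\ref{explicit}), such that $k\zeta_{\bar\eta}\in n\CH_1(W)$. Replace $W$ by the union of its Galois conjugates, and spread it out over a dense open set $T^\circ\subset T$. After shrinking $T^\circ$, the $W_t$, together with our curves, form a topological fibre bundle. For $t\in T^\circ$ we then have $k[\zeta_t]=0$ in $H_2(W_t,\Z/n)$, and $U_t$ restricts to zero on $W_t$.

The number $\langle\tilde\beta,\zeta_\gamma\rangle$ is invariant under free homotopy, so we may assume that $\gamma$ lies in $T^\circ$. In the Wang sequence
$$H_3(W_t,\Z/n)\to H_3(W_\gamma,\Z/n)\to H_2(W_t,\Z/n),$$
the class $k\zeta_\gamma$ maps to $k[\zeta_t]=0$. It thus comes from $H_3(W_t,\Z/n)$, on which $\tilde\beta$ vanishes.
\cqfd

\noindent{\bf Proof of Theorem \ref{cycles}.} We construct a loop $\gamma$ and an extension $\tilde\beta$ of $\beta$ with $\langle\tilde\beta,\zeta_\gamma\rangle=\pm1$. The computation is modelled on that of the Johnson homomorphism on a bounding pair (see \cite{Ha}).

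Choose $t$ and the path so that its part from $x_1$ to $x_4$ lies in a disc $\DD'$, and its part from $x_5$ to $x_8$ lies in a disc $\DD''$, where $\DD'$ and $\DD''$ are disjoint discs in $\DD\setminus o$. Each contains four branch points, so the double cover is trivial outside $\DD'\cup\DD''$. As $m$ is prime to $n$, there is a loop $\lambda$ in $C\setminus(\DD''\cup o)$ with $(j^*a)(\lambda)=1$ which lifts to a loop in $C'$.

Keep $s$, $y$, $\mathcal P$ and $\DD''$ fixed. Move the disc $\DD'$, with its four points, once around $\lambda$, so that it returns by the identity. The double cover follows, and stays trivial outside the two discs. This property determines the cover, so $\mathcal N$ returns to its initial value. We close the path in the $\mathbb G_m$-fibre. A full turn in that fibre exchanges the two sheets, so we can close it in such a way that the sheets outside the discs are not exchanged. This defines $\gamma$.

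Let $\Sigma'$ and $\Sigma''$ be the parts of $\Sigma$ over $\DD'$ and $\DD''$. By our choices, the monodromy of $D$ along $\gamma$ is the identity on both. So the three-manifold $D_\gamma$ contains $\Sigma'\times S^1$ and $\Sigma''\times S^1$, and these are disjoint from each other and from their images under $\tau$. For $i=1,2,5,6$, let $\tilde\delta_i\in H^1(D_\gamma,\Z/n)$ be dual to the product of the $i$-th circle with $S^1$. The surface $S$ is constant along $\gamma$, and
$$\tilde\beta=a\times(\tilde\delta_1\times\tilde\delta_2-\tilde\delta_5\times\tilde\delta_6)$$
extends $\beta$ to $X_\gamma=S\times(D_\gamma\times_{S^1}D_\gamma)$.

We evaluate $\tilde\beta$ on the terms of (\ref{explicit}). The terms $Z_2$ and $\tau Z_2$ give zero, since they project to a point of $S$. The terms $Z_3$ and $\tau Z_3$ give zero, since the cycles which they sweep out project to a one-dimensional subset of $D_\gamma\times_{S^1}D_\gamma$. The term $\tau Z_1$ gives zero, since $\tilde\delta_i$ and $\tau^*\tilde\delta_{i+1}$ have disjoint supports. There remains
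$$\int_{D_\gamma}(j\varphi)^*a\cup(\tilde\delta_1\cup\tilde\delta_2-\tilde\delta_5\cup\tilde\delta_6).$$
Each of the two products in the bracket is dual to a circle $\{{\rm point}\}\times S^1$. The first circle maps to a loop of $C$ homotopic to $\lambda$, and the second maps to a point. So the integral is $\pm1$.

By Lemmas \ref{inU} and \ref{wang}, $\zeta_{\bar\eta}$ has order $n$ in $\CH^3(X_{\bar\eta})/n$. The family is defined over a countable field. So, for very general $t\in T(\C)$, the pair $(X_t,\zeta_t)$ is isomorphic to $(X_{\bar\eta},\zeta_{\bar\eta})$ as an abstract scheme with a cycle, and $\zeta_t$ has the same property.
\cqfd

\section{Consequences for abelian varieties}

In Theorem \ref{cycles} the variety depends on $n$. If we allow cycles which are algebraically equivalent to zero, one variety serves for all $n$. We use the abelian fourfolds on which Rosenschon and Srinivas \cite{RS} and Totaro \cite{T2} found infinite torsion, and we rely on two known results.

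First, let $A$ be the Jacobian of a very general curve of genus three. For every prime $\ell$, the group $\CH^2(A)/\ell$ is infinite (\cite{T2}, Th.~3.1), while $\CH^2(A)[\ell]$ is finite \cite{MS}. So $\CH^2(A)\otimes\Q/\Z$ has infinite $\ell$-torsion.

Second, let $E$ be an elliptic curve whose $j$-invariant is transcendental over a countable field of definition of $A$. By a theorem of Schoen (\cite{Sn}, Th.~0.2, together with the rigidity theorem of \cite{L}), the exterior product
\begin{equation}\label{ext}
\CH^2(A)\otimes\Pic(E)_{\rm tors}\to\CH^3(A\times E)
\end{equation}
is injective.

\begin{theo}\label{abelian}
For $A$ and $E$ as above, $F^\infty\CH^3(A\times E)$ contains a direct sum of infinitely many copies of $\Q/\Z$.
\end{theo}

\pf Let $\xi\in\Pic(E)$ have order $n\geq2$. We first show that $\xi$ is the pull-back of an admissible cycle. Let $E_1\to E$ be the $G$-torsor defined by $\xi$, and form the surface $S=(C\times E_1)/G\to E$ of section 4. Let $w\in\Pic(S)[n]$ be the line bundle of the torsor $a$. It has degree zero on the fibres. It is trivial on the section $o$, because $G$ fixes $(\infty,1)\in\widetilde C$. Hence $\rho w=w$, and $w$ is admissible by Lemma \ref{surface}. On the orbit of $(1,\infty)\in\widetilde C$ the actions of $G$ and $H$ coincide. This orbit gives a second section of $S\to E$, on which $w$ restricts to $\pm\xi$.

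Let $z\in\CH^2(D^3)$ and $\nu$ be as in Proposition \ref{diag}, 2). We deduce that $\nu^{2k}z\times\xi\in F^k$ for all $k$ and all $\xi\in\Pic(E)_{\rm tors}$. As this last group is divisible, $z\times\xi\in F^\infty$.

Every irreducible curve in $A$ is the image of a map $f:D\to A$ with $D$ of genus at least three. The cycle $z$ is the modified diagonal of Gross and Schoen \cite{GS}. Its image under $(x_1,x_2,x_3)\mapsto\sum f(x_i)$ is algebraically equivalent to $\Phi(f_*D)$, where
$$\Phi=[3]_*-3\,[2]_*+3.$$
Let $\mathcal Q$ be the source of (\ref{ext}). Algebraically trivial cycles, being divisible, do not contribute to $\mathcal Q$, and the degree of $f$ can be absorbed in $\xi$. It follows that (\ref{ext}) embeds $\Phi\mathcal Q$ in $F^\infty\CH^3(A\times E)$.

By Beauville's theorem \cite{Be}, $\CH^2(A)_\Q$ is the sum of three subspaces on which $[k]_*$ acts by $k^2$, $k^3$ and $k^4$. The Fourier transform identifies the first one with ${\rm NS}(A)_\Q$. On the other two, $\Phi$ acts by $6$ and $36$. So $\mathcal Q/\Phi\mathcal Q$ is a torsion quotient of a finite-dimensional $\Q$-vector space, and its $\ell$-torsion is finite. The divisible torsion group $\Phi\mathcal Q$ therefore has infinite $\ell$-torsion for every $\ell$, which proves the theorem.
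\cqfd

We do not know whether every torsion one-cycle which is homologous to zero and has trivial Abel--Jacobi invariant belongs to $F^\infty$.

\end{document}
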